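# Learning a mixture of arbitrarily many subspaces is equivalent to learning noisy parities

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider mixtures of uniform distributions on $k$ affine subspaces of $\mathbb F_2^n$. The number $k$ may grow with $n$, and the subspaces may overlap or contain one another in any pattern. Chen, De and Vijayaraghavan showed that the case $k=2$ already contains learning parities with noise (LPN). This raises a question: *do more components make the problem harder than LPN?* We prove that they do not.

1. Given an LPN solver, every mixture with weights at least $w$ can be learned to total variation error $\epsilon$ with overhead $\mathrm{poly}(n,1/w,1/\epsilon)$. The two problems are therefore polynomial-time equivalent.
2. Unconditionally, mixtures of up to $2^{n^{0.9}}$ subspaces can be learned *agnostically* in time $2^{O(n/\log n)}$, to within twice the optimal Hellinger error.
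3. Every component can be list-recovered up to $O(\log(1/w))$ dimensions, which is optimal up to a constant factor.

The same method shows that an LPN solver can replace the membership queries in the algorithmic polynomial Freiman–Ruzsa theorem.

## 1 Introduction

For most mixture models, the main algorithmic difficulty is the dependence on the number $k$ of components. Over the reals, the algebraic method of Vidal [Vid03] recovers a union of $k$ subspaces in time $n^{O(k)}$. Over the Boolean cube, Chen and Moitra [CM19] learn mixtures of $k$ subcubes in time roughly $n^{O(\log k)}$.

Chen, De and Vijayaraghavan [CDV21] studied mixtures of two subspaces of $\mathbb F_2^n$. They recover both subspaces in polynomial time if neither contains the other, or if the ratio of their dimensions is bounded away from one and the weights are constant. They also show that a mixture of the whole space and a hyperplane is the same problem as LPN. They ask whether LPN is the only computational barrier, and their results answer this for two components outside a range of nested cases.

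With many components, a mixture can contain many interacting noisy-parity problems, in unknown bases and at very different dimensions. Even mixtures of subcubes include the distributions defined by decision trees. The components also cease to be identifiable. For example, the equal mixture of the three lines in $\mathbb F_2^2$ is also a mixture of $\mathbb F_2^2$ and $\{0\}$.

**Question.** *Is learning a mixture of polynomially many subspaces, in arbitrary position, any harder than LPN?*

Our main result is that it is not. In LPN with *bias* $\theta$, one must find $s\in\mathbb F_2^n$ from examples $(a,\langle s,a\rangle+e)$. Here $a$ is uniform and $e=1$ with probability $(1-\theta)/2$, independently. Throughout, $T(n,\theta)$ is the running time of an arbitrary algorithm for this problem. A hypothesis distribution is *explicit* if it comes with procedures for sampling from it and for evaluating its probability mass function.

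**Theorem 1.** *Let $D$ be a mixture of any number of affine subspaces of $\mathbb F_2^n$, with all weights at least $w$. Given $w$, $\epsilon$ and samples from $D$, the algorithm* Learn-Mixture *behaves as follows.*

1. *It runs in time $\mathrm{poly}(n,1/w,1/\epsilon,T(n,\theta))$, where $\theta=\Omega(\epsilon^6w/n)$.*
2. *With probability $0.9$, it outputs an explicit $h$ with $d_{TV}(D,h)\le\epsilon$. Sampling and evaluating $h$ take time $\mathrm{poly}(n,1/w,1/\epsilon)$ and do not use the LPN solver.*

The converse holds already for two components (Proposition 20). Hence **LPN is solvable in time $\mathrm{poly}(n,1/\theta)$ if and only if all mixtures of affine subspaces are learnable in time $\mathrm{poly}(n,1/w,1/\epsilon)$.** No separation or incomparability is assumed, and $k$ does not appear in any exponent.

The fastest known algorithm for LPN, due to Blum, Kalai and Wasserman [BKW03], takes time $2^{O(n/\log n)}$. Our second result matches this bound without assuming anything about the data. Write $d_H(P,Q)=\|\sqrt P-\sqrt Q\|_2$ for the Hellinger distance. Let $\mathrm{opt}_k(D)$ be the least Hellinger distance from $D$ to a mixture of $k$ affine subspaces with arbitrary weights.

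**Theorem 2.** *Let $D$ be any distribution on $\mathbb F_2^n$, and let $k,1/\epsilon\le 2^{n^{0.9}}$. From samples of $D$, in time $2^{O(n/\log n)}$ and with probability $0.9$, one can compute an explicit $h$ with*
$$d_H(D,h)\le 2\,\mathrm{opt}_k(D)+\epsilon .$$

We know of no earlier $2^{o(n)}$-time algorithm for unrestricted mixtures of polynomially many subspaces, even without noise. Time $2^{o(n/\log n)}$ would improve on [BKW03].

The guarantees in [CDV21] concern the subspaces themselves, and not only the distribution.

**Question.** *When the components are not identifiable, how accurately can they still be located?*

**Theorem 3.** *Let $w\le1/2$. Call an affine subspace $A$ a $w$-component of $D$ if $D(x)\ge w/|A|$ for all $x\in A$. With probability $0.9$, one can compute a list of $\mathrm{poly}(n/w)$ affine subspaces with the following guarantee. For every $w$-component $A$, some listed $V$ satisfies*
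$$\dim V=\dim A,\qquad \dim(V\cap A)\ge\dim A-O(\log(1/w)).$$

1. *If $D$ is a mixture with weights at least $w$, the time is $\mathrm{poly}(n,1/w,T(n,w^{O(1)}/n))$.*
2. *If $D$ is arbitrary and $w\ge2^{-n^{0.9}}$, the time is $2^{O(n/\log n)}$.*

The second case allows a $1-w$ fraction of arbitrary outliers. A loss of $\log_2(1/w)$ dimensions is unavoidable (Remark 19).

Our last result concerns sets that only approximately resemble subspaces. Gowers, Green, Manners and Tao [GGMT25] proved Marton's conjecture: a set with doubling constant $K$ is covered by $K^{O(1)}$ cosets of a subspace no larger than the set. Following [CBADG26], Arunachalam, Dutt, Grewal and Gupte [ADGG26] find such a subspace in time $\mathrm{poly}(n,K)$ from samples *and membership queries*. Peng [Pen26] showed that a version with corrupted samples and no queries is LPN-hard. We give a reduction in the other direction.

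**Theorem 4.** *Let $K\ge2$, and let $S,B\subseteq\mathbb F_2^n$ be nonempty sets with $|S+S|\le K|S|$ and $|S\cap B|\ge\max(|S|,|B|)/K$. Given only $K$ and uniform samples from $B$, one can compute a list of linear subspaces in time $\mathrm{poly}(n,K,T(n,K^{-O(1)}/n))$. With probability $0.9$, some listed $V$ has $|V|\le|S|$, and $K^{O(1)}$ cosets of $V$ cover $S$. If $B=S$, the list can be reduced to one subspace.*

**Earlier reductions.** Feldman, Gopalan, Khot and Ponnuswami [FGKP09] reduced agnostic learning of parities under the uniform distribution to LPN, and with it learning DNF formulas. Beretta [Ber25] proved that learning junta distributions is equivalent to learning sparse noisy parities. In both settings the relevant densities are bounded in terms of the running time. A mixture of subspaces can have exponentially large density, at up to $n$ different scales.

**Limitations.** Our hypothesis $h$ is not itself a mixture of subspaces. As in [CDV21], the running time in Theorem 1 depends on the smallest weight. We do not know whether an LPN solver alone can remove this dependence or give the agnostic guarantee of Theorem 2.

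### 1.1 Overview of Techniques

**Replacing subspaces by graphs.** In random coordinates $x=(y,z)$, a $d$-dimensional subspace is, with constant probability, the graph of an affine map $z=L(y)$ on $\mathbb F_2^d$. One might try to list all affine maps that fit a noticeable fraction of the data. This list is exponentially long, because every rank-one perturbation of $L$ agrees with $L$ on half of the inputs.

We instead learn a *nonlinear* function $f$ whose graph captures almost as much mass as the best subspace. The graph still has exactly $2^d$ points and is easy to sample. We learn the bits of $f$ from last to first, as in policy search by dynamic programming [BKNS03]. Each bit must be predicted well on the unknown event that the earlier bits agree with $L$. The indicator of that event is an average of parities. A parity learner therefore suffices to run the residual-fitting method of [HKRR18, GHKRW23].

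**Removing one scale at a time.** The reduction of [FGKP09] needs bounded density, so before working in dimension $d$ we must discard the components of much smaller dimension. They must be discarded almost entirely, since the solver may fail on even slightly wrong inputs. Learning them more accurately would need a slower solver, and this cost would compound over the scales.

We avoid this by learning only half of each component. A few translates of that half, by sums of two samples, cover the *whole* component. Thus no error passes from one scale to the next.

**From graphs to a density.** We add graphs greedily to a mixture to increase its likelihood, following Li and Barron [LB99]. At termination, the first-order optimality condition holds approximately in the direction of every subspace. Maximum likelihood over a convex class is known to be robust in Hellinger distance [BB18]. We use a short inequality of this type that gives the factor $2$.

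**Returning to subspaces.** A learned graph can be queried anywhere, even though the data cannot. We may therefore apply the query algorithm of [ADGG26] to it. This gives Theorems 3 and 4. Theorems 1 and 2 use no additive combinatorics.

## 2 Preliminaries

**Definition 5.** Let $U_A$ be the uniform distribution on $A$. A *mixture of affine subspaces* is a distribution $\sum_{i=1}^kw_iU_{A_i}$, where the $A_i\subseteq\mathbb F_2^n$ are affine subspaces and the weights $w_i\ge0$ sum to $1$. The subspaces, their dimensions and the weights are unknown to the learner.

**Definition 6.** A *$d$-graph* is a set $G=\{R^{-1}(y,f(y)):y\in\mathbb F_2^d\}$, where $R$ is an invertible $n\times n$ matrix and $f:\mathbb F_2^d\to\mathbb F_2^{n-d}$ is given by a circuit.

A $d$-graph has $2^d$ points. One evaluation of $f$ suffices to test membership in it or to sample from it uniformly. Its translates are also $d$-graphs.

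### Some useful notation

1. We identify a distribution with its mass function and write $\chi_s(y)=(-1)^{\langle s,y\rangle}$. Recall that $d_{TV}\le d_H$.
2. A set $E$ is a *$(d,\Lambda)$-filter* for $D$ if $D(x)\le\Lambda2^{-d}$ for all $x\notin E$. Filters are given by membership circuits.
3. A *source* on $\mathbb F_2^d$ produces independent copies of a random pair $(y,\beta)\in\mathbb F_2^d\times[-1,1]$. It is *$\Lambda$-spread* if $\nu(a)=\mathbb E[|\beta|\mathbf 1_{y=a}]$ satisfies $2^d\sum_a\nu(a)^2\le\Lambda$.
4. The LPN solver is given $\theta$ and succeeds with probability $2/3$ over a uniform secret. It reads at most $T(n,\theta)$ examples, and $T$ is nondecreasing in $n$ and $1/\theta$.

### Some useful facts

**Fact 7** (Kalai, Mansour and Verbin [KMV08]). *Given examples $(y,b)$ from any distribution on $\mathbb F_2^n\times\{\pm1\}$, in time $2^{O(n/\log n)}$ one can compute, with constant probability, a circuit $g$ with*
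$$\Pr[g(y)\ne b]\le\min_s\Pr[\chi_s(y)\ne b]+2^{-n^{0.99}}.$$

**Fact 8** ([GGMT25]). *If $K\ge2$ and $|S+S|\le K|S|$, then $S$ is covered by $K^{O(1)}$ cosets of a subspace of size at most $|S|$.*

**Fact 9** (Quadratic Goldreich–Levin [ADGG26]). *There is a constant $C$ with the following property. Suppose $F:\mathbb F_2^n\to[-1,1]$ satisfies $|\mathbb E[F(-1)^{q^*}]|\ge\zeta$ for some polynomial $q^*$ of degree at most $2$. With queries to $F$, in time $\mathrm{poly}(n,1/\zeta,\log(1/\delta))$ and with probability $1-\delta$, one can find such a polynomial $q$ with $|\mathbb E[F(-1)^q]|\ge\zeta^C$.*

The next lemma adapts [FGKP09] and [KMV08] to our setting. Its proof is in Appendix A.

**Lemma 10** (Parity finder). *Given a source on $\mathbb F_2^d$ with $d\le n$ and an accuracy $\gamma$, one can find a circuit $g:\mathbb F_2^d\to\{\pm1\}$ with*
$$\mathbb E[\beta g(y)]\ge\max_s|\mathbb E[\beta\chi_s(y)]|-\gamma$$
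*in either of two modes.*

1. LPN mode. *If the source is $\Lambda$-spread, the time is $\mathrm{poly}(n,\Lambda,1/\gamma,T(n,\gamma/2))$, and $g$ is a signed parity.*
2. Unconditional mode. *If $\gamma\ge2^{-n^{0.95}}$, the time is $2^{O(n/\log n)}$ for every source.*

**Conventions.** Every routine below can run in either mode. Assumptions involving $\Lambda$ are needed only in LPN mode.

A routine is *efficient* if its number of steps is polynomial in $n$ and in its parameters ($k$, $1/w$, $\Lambda$ and inverse accuracies). A step is an elementary operation, a sample, a call to the parity finder, or an evaluation of a circuit supplied as input or returned by the finder. The graphs we output never contain the circuits used to weight or filter their training data, so evaluation costs do not compound.

Expectations are estimated on fresh samples using Hoeffding's inequality. Each estimate and each subroutine can be given failure probability $\delta$ at a cost polynomial in $\log(1/\delta)$. We take a union bound and condition on all of them succeeding. Every routine is stopped at its time bound, even if its assumptions fail.

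## 3 Competing with the Best Subspace

This section proves the following theorem, on which all our algorithms rest.

**Theorem 11.** *The efficient algorithm* Find-Graph *takes samples from $D$, a dimension $d$, an accuracy $\epsilon$, and a function $\varphi:\mathbb F_2^n\to[0,1]$ that vanishes on a $(d,\Lambda)$-filter. It returns a $d$-graph $G$ such that*
$$\mathbb E_D[\varphi\mathbf 1_G]\ge\mathbb E_D[\varphi\mathbf 1_A]-\epsilon$$
*for every $d$-dimensional affine subspace $A$. It calls the parity finder with accuracy $\epsilon/(20n)$.*

We first solve the problem in fixed coordinates. Algorithm 1 constructs Boolean functions $f_j(y,z_{<j})$. They define $f(y)=z$ by the recursion $z_j=f_j(y,z_{<j})$.

---

**Algorithm 1:** Learn-Map

**Input:** samples $(y,z,\varphi)\in\mathbb F_2^d\times\mathbb F_2^m\times[0,1]$ with $d+m\le n$, and an accuracy $\epsilon$.

**Output:** a function $f:\mathbb F_2^d\to\mathbb F_2^m$.

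Set $\gamma=\epsilon/(10n)$. For $j=m,m-1,\dots,1$:

1. Set $W_j=\varphi\prod_{i>j}\mathbf 1[z_i=f_i(y,z_{<i})]$ and $b=(-1)^{z_j}$. Initialize a function $p(y,z_{<j})$ to $0$. Write $\sigma=\mathrm{sign}(p)$ for the sign of the current $p$, with $\mathrm{sign}(0)=1$.
2. Draw $O(\gamma^{-1}\log(1/\delta))$ uniform vectors $u\in\mathbb F_2^{j-1}$. For each $u$ and each $\tau\in\{1,\sigma\}$, run the parity finder with accuracy $\gamma$ on $(y,\beta_{u,\tau})$, where
$$\beta_{u,\tau}=\tfrac12W_j\,(b-p)\,\tau\,\chi_u(z_{<j}).$$
For each output $g$, estimate $\mathbb E[\beta_{u,\tau}g(y)]$ to within $\gamma$.
3. If some estimate is at least $2\gamma$, set $\psi=\tau\chi_u(z_{<j})g(y)$ for that choice. Replace $p$ by $p+2\gamma\psi$, clipped to $[-1,1]$, and return to Step 2.
4. Otherwise, define $f_j$ by $(-1)^{f_j}=\sigma$.

---

**Lemma 12.** *If $(y,\varphi)$ is $\Lambda$-spread, then* Learn-Map *is efficient. For every affine $L:\mathbb F_2^d\to\mathbb F_2^m$, its output satisfies*
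$$\mathbb E[\varphi\mathbf 1_{z=f(y)}]\ge\mathbb E[\varphi\mathbf 1_{z=L(y)}]-\epsilon .$$

*Proof.* Since $|\beta_{u,\tau}|\le\varphi$, every source given to the finder is $\Lambda$-spread.

Fix $j$ and consider the potential $\mathbb E[W_j(b-p)^2]$, which starts at no more than $1$. At an update, $\mathbb E[W_j(b-p)\psi]\ge2\gamma$. Clipping cannot increase $|b-p|$, so the potential falls by at least $8\gamma^2-4\gamma^2$. There are therefore at most $1/(4\gamma^2)$ updates. Each adds one output of the finder and a small amount of arithmetic to the circuit for $p$.

Put $\alpha(u,\tau)=\max_s|\mathbb E[\beta_{u,\tau}\chi_s(y)]|$, which is at most $1$. A sampled $u$ with $\alpha(u,\tau)>4\gamma$ triggers an update. When Step 4 is reached, at most a $\gamma$ fraction of all $u$ can therefore have this property. Thus
$$\mathbb E_u\,\alpha(u,\tau)\le5\gamma\qquad\text{for }\tau\in\{1,\sigma\}.\tag{1}$$

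Now fix $L$. Extend the definition of $W_j$ to $j=0$, and let
$$V_j=\mathbb E\big[W_j\,\mathbf 1[z_{\le j}=L_{\le j}(y)]\big].$$
Then $V_m=\mathbb E[\varphi\mathbf 1_{z=L(y)}]$ and $V_0=\mathbb E[\varphi\mathbf 1_{z=f(y)}]$.

Write $I=\mathbf 1[z_{<j}=L_{<j}(y)]$ and $c=(-1)^{L_j(y)}$. Because $p(c-\sigma)\le0$ pointwise,
$$V_j-V_{j-1}=\tfrac12\mathbb E[W_jI\,b\,(c-\sigma)]\le\tfrac12\mathbb E[W_jI\,(b-p)(c-\sigma)].$$
Substitute $I=\mathbb E_u[\chi_u(z_{<j})\chi_u(L_{<j}(y))]$. The right side becomes
$$\mathbb E_u\Big[\mathbb E\big[\beta_{u,1}\,\chi_u(L_{<j}(y))\,c\big]-\mathbb E\big[\beta_{u,\sigma}\,\chi_u(L_{<j}(y))\big]\Big].$$
Both $\chi_u(L_{<j}(y))\,c$ and $\chi_u(L_{<j}(y))$ are signed parities of $y$. By (1), $V_j-V_{j-1}\le10\gamma$. Summing over $j$ proves the lemma. ∎

**Proof of Theorem 11.** Fix an $A$ maximizing $\mathbb E_D[\varphi\mathbf 1_A]$, and choose a uniformly random $d\times n$ matrix $\pi$. It is a bijection from $A$ to $\mathbb F_2^d$ with probability $\prod_{i=1}^d(1-2^{-i})>1/4$.

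The measure $\nu=\varphi D$ has total mass at most $1$ and is pointwise at most $\Lambda2^{-d}$. Two distinct points collide under $\pi$ with probability $2^{-d}$. Hence
$$\mathbb E_\pi\Big[2^d\sum_a\nu(\pi^{-1}(a))^2\Big]\le2^d\sum_x\nu(x)^2+1\le\Lambda+1.$$
By Markov's inequality, with probability at least $1/8$ the map $\pi$ is bijective on $A$ and the source $(\pi x,\varphi(x))$ is $8(\Lambda+1)$-spread.

Discard $\pi$ if its rank is less than $d$. Otherwise complete it to an invertible map $x\mapsto(y,z)$, and run Learn-Map with accuracy $\epsilon/2$. On the good event, $A$ is the graph of an affine map in these coordinates, so Lemma 12 gives a graph within $\epsilon/2$ of optimal. Repeat $O(\log(1/\delta))$ times, estimate the value of each graph to within $\epsilon/4$, and return the best. ∎

**Corollary 13.** *Given a $(d,\Lambda)$-filter $E$ and $\xi>0$, one can efficiently find a union $\Gamma$ of $\lceil2/\xi\rceil$ many $d$-graphs such that $D(A\setminus(E\cup\Gamma))\le\xi$ for every $d$-dimensional affine subspace $A$.*

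*Proof.* Start with $\Gamma=\emptyset$. In each of $\lceil2/\xi\rceil$ rounds, run Find-Graph with accuracy $\xi/2$ and $\varphi=1-\mathbf 1_{E\cup\Gamma}$, and add the result to $\Gamma$. If some $A$ violates the conclusion, then every round added more than $\xi/2$ of new mass. The total would exceed $1$. ∎

## 4 Learning Mixtures of Arbitrarily Many Subspaces

We now prove Theorems 1 and 2. The first step is to construct small filters at every scale. This is the only step that uses the lower bound on the weights.

**Lemma 14.** *Let $D$ be a mixture of affine subspaces with weights at least $w$, and let $0<\eta\le1/4$. With probability $0.99$, one can efficiently construct sets $E_0,\dots,E_n$ such that $|E_d|\le\eta2^d$ and $E_d$ is a $(d,\Lambda)$-filter, where $\Lambda=O(n/(\eta w^3))$. The parity finder is called with accuracy $\Omega(w/n)$.*

*Proof.* Set
$$r=\lceil(4n+20)/w^2\rceil,\qquad N=r\lceil8/w\rceil,\qquad c=\lceil\log_2(2N/\eta)\rceil,\qquad\Lambda=2^c.$$
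By induction on $d$, we construct a union $C_d$ of $N$ many $d$-graphs that contains every $d$-dimensional component of the mixture.

Suppose $C_e$ is known for all $e<d$. Let $E_d=\bigcup_{e\le d-c}C_e$, which is empty if $d<c$. Then
$$|E_d|\le2N2^{d-c}\le\eta2^d.$$
A point outside $E_d$ lies only in components of dimension greater than $d-c$, so its mass is at most $2^{c-d}$. Thus $E_d$ is a $(d,\Lambda)$-filter.

Apply Corollary 13 with this filter and $\xi=w/4$, obtaining $\Gamma$. Let $A_i$ be a $d$-dimensional component. Each of its points has mass at least $w2^{-d}$, so at most a quarter of them lie outside $E_d\cup\Gamma$. At most a quarter lie in $E_d$. Hence $\Gamma$ contains at least half of $A_i$.

Draw fresh independent samples $a_1,a_1',\dots,a_r,a_r'$ from $D$, and set
$$C_d=\bigcup_{t=1}^r(\Gamma+a_t+a_t').$$
Fix $x\in A_i$. With probability at least $w^2$, both $a_t$ and $a_t'$ are drawn from component $i$. In that case $x+a_t+a_t'$ is uniform on $A_i$. Therefore
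$$\Pr[x\notin C_d]\le(1-w^2/2)^r\le e^{-2n-10}.$$
A union bound over all $x$ and $d$ completes the induction. The parameters $N$ and $\Lambda$ are the same at every scale. ∎

The following claim turns approximate optimality of the likelihood into a bound on Hellinger distance.

**Claim 15.** *Let $D$ and $h$ be distributions with $h>0$. Let $Q\ge0$ have total mass at most $1$, and suppose $\sum_xD(x)Q(x)/h(x)\le1+\kappa$ with $\kappa\ge0$. Then*
$$d_H(D,h)\le2\sqrt{2+\kappa-2\rho},\qquad\text{where }\rho=\sum_x\sqrt{D(x)Q(x)}.$$

*Proof.* Put $v=\sqrt{DQ/h}$. At each point, $(DQ)^{1/4}$ is the geometric mean of $\sqrt D$ and $\sqrt Q$. It is also the geometric mean of $v$ and $\sqrt h$. A geometric mean lies between its arguments, so
$$|\sqrt D-\sqrt h|\le|\sqrt D-\sqrt Q|+|v-\sqrt h|.$$
We have $\|\sqrt D-\sqrt Q\|_2^2\le2-2\rho$. Since $\langle v,\sqrt h\rangle=\rho$ and $\|v\|_2^2\le1+\kappa$, we also have $\|v-\sqrt h\|_2^2\le2+\kappa-2\rho$. The triangle inequality finishes the proof. ∎

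---

**Algorithm 2:** Fit-Mixture

**Input:** samples from $D$, an integer $k$, an accuracy $\epsilon\le1$, and sets $E_0,\dots,E_n$.

**Output:** a mixture $h$ of uniform distributions on graphs.

1. Set $\xi=\epsilon^2/32$, $M=2k/\xi^2$, $\lambda=\xi/(2M^2)$ and $h=U_{\mathbb F_2^n}$.
2. For each $d=0,\dots,n$, define
$$\varphi_d(x)=\mathbf 1[x\notin E_d]\cdot\min\Big\{1,\frac{2^{-d}}{Mh(x)}\Big\}.$$
Run Find-Graph on $(d,\varphi_d)$ with accuracy $\xi/M$ to obtain $G_d$. Estimate $M\,\mathbb E_D[\varphi_d\mathbf 1_{G_d}]$ to within $\xi$.
3. If the estimate for some $d$ is at least $1+2\xi$, replace $h$ by $(1-\lambda)h+\lambda U_{G_d}$ and return to Step 2. Otherwise return $h$.

---

**Lemma 16.** *Let $D$ be any distribution. Suppose each $E_d$ is a $(d,\Lambda)$-filter with $|E_d|\le\xi^22^d$. Then* Fit-Mixture *is efficient, and its output satisfies $d_H(D,h)\le2\,\mathrm{opt}_k(D)+\epsilon$.*

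*Proof.* We first bound the number of updates. The quantity $\mathbb E_D[\ln h]$ starts at $-n\ln2$ and never exceeds $0$.

At an update, let $Z=M\varphi_d\mathbf 1_{G_d}$. Then $0\le Z\le\min\{M,U_{G_d}/h\}$ and $\mathbb E_DZ\ge1+\xi$. Since $\ln(1+t)\ge t-t^2$ for $t\ge-1/2$, the increase in $\mathbb E_D[\ln h]$ is at least
$$\mathbb E_D\ln(1+\lambda(Z-1))\ge\lambda\xi-\lambda^2M^2=\frac{\xi^2}{4M^2}.$$
So there are at most $4nM^2/\xi^2$ updates.

At termination, every affine subspace $A$, of any dimension $d$, satisfies
$$M\,\mathbb E_D[\varphi_d\mathbf 1_A]\le1+4\xi\le2.\tag{2}$$

Let $P=\sum_{i=1}^kw_iU_{A_i}$ be any mixture, and write $d_i=\dim A_i$. We modify $P$ twice, first removing the filters and then capping each component:
$$P'=\sum_iw_i\,2^{-d_i}\,\mathbf 1_{A_i\setminus E_{d_i}},\qquad Q=\sum_iw_i\min\{2^{-d_i},Mh\}\,\mathbf 1_{A_i\setminus E_{d_i}}.$$
Then $Q\le P'\le P$ and $Q/h=\sum_iw_iM\varphi_{d_i}\mathbf 1_{A_i}$. By (2), Claim 15 applies to $Q$ with $\kappa=4\xi$.

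It remains to bound $\rho=\sum\sqrt{DQ}$ from below. The function $P-P'$ has mass at most $\xi^2$. By Cauchy–Schwarz,
$$\sum\sqrt{DP}-\sum\sqrt{DP'}\le\sum\sqrt{D(P-P')}\le\xi .$$
Let $X=\{x:Q(x)\ne P'(x)\}$. Each $x\in X$ has $x\in A_i$ and $\varphi_{d_i}(x)=1$ for some $i$. By (2), $D(X)\le2k/M=\xi^2$. Consequently
$$\sum\sqrt{DP'}-\rho\le\sum_X\sqrt{DP'}\le\xi .$$
Since $d_H(D,P)^2=2-2\sum\sqrt{DP}$, Claim 15 gives
$$d_H(D,h)\le2\sqrt{d_H(D,P)^2+8\xi}\le2\,d_H(D,P)+\epsilon.\qquad∎$$

**Proof of Theorem 1.** Learn-Mixture works in LPN mode. It constructs the filters of Lemma 14 with $\eta=\xi^2$, and then runs Fit-Mixture with $k=\lfloor1/w\rfloor$. Since $\mathrm{opt}_k(D)=0$, Lemma 16 gives $d_{TV}(D,h)\le d_H(D,h)\le\epsilon$.

We have $\Lambda=\mathrm{poly}(n,1/w,1/\epsilon)$. Every call to the finder has accuracy $\Omega(\xi/(Mn))=\Omega(\epsilon^6w/n)$, so Lemma 10 gives the running time. The output is a mixture of $\mathrm{poly}(n,1/w,1/\epsilon)$ graphs. Each is built from $\mathrm{poly}(n,1/w,1/\epsilon)$ signed parities, which gives the bounds on sampling and evaluation. ∎

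**Proof of Theorem 2.** Run Fit-Mixture in unconditional mode with every $E_d=\emptyset$. For large $n$, the finder's accuracy is $(\epsilon/(kn))^{O(1)}\ge2^{-n^{0.95}}$. There are $2^{O(n^{0.9})}$ calls to the finder, each returning a circuit of size $2^{O(n/\log n)}$. Each example supplied to the finder therefore costs $2^{O(n/\log n)}$, and the total time has the same form. Lemma 16 gives the error bound. ∎

## 5 Recovering the Components

In this section we prove Theorems 3 and 4. We first extract the affine parts of a function that we can query. Encoding a map $f$ by the phase $\chi_u(f(y))$ is a standard device [GT10, Lov12].

**Claim 17.** *Let $d+m\le n$ and $\zeta\le1/2$. With queries to $f:\mathbb F_2^d\to\mathbb F_2^m$, in time $\mathrm{poly}(n,1/\zeta)$ one can find a list of $\zeta^{-O(1)}$ affine maps with the following property. Let $\Omega$ be the set of points where $f$ agrees with none of them. Then every affine $L$ satisfies*
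$$\Pr_y[y\in\Omega,\ f(y)=L(y)]<\zeta.$$

*Proof.* We build the list greedily. Suppose that some $L$ violates the conclusion for the current $\Omega$. The function $F(y,u)=\mathbf 1_\Omega(y)\chi_u(f(y))$ then has correlation at least $\zeta$ with the quadratic phase $\chi_u(L(y))$. Fact 9 finds a quadratic $q$ with correlation at least $\kappa=\zeta^C$ in absolute value.

Write $q(y,u)=q_1(y)+\langle u,Ny\rangle+q_2(u)$ for a matrix $N$, and set $J(v)=\mathbb E_u[(-1)^{q_2(u)}\chi_v(u)]$. Then
$$\mathbb E_y\big[\mathbf 1_\Omega(y)\,|J(f(y)+Ny)|\big]\ge\kappa.$$
Hence, with probability at least $\kappa/2$, we have both $y\in\Omega$ and $|J(f(y)+Ny)|\ge\kappa/2$. By Parseval's identity, at most $4/\kappa^2$ vectors $v$ have $|J(v)|\ge\kappa/2$. So some $v$ satisfies
$$\Pr_y[y\in\Omega,\ f(y)=Ny+v]\ge\kappa^3/8.$$

Sampling values of $f(y)+Ny$ produces this $v$ as a candidate. Estimate the displayed probability for each candidate to within $\kappa^3/32$. If some estimate is at least $3\kappa^3/32$, add the corresponding map $y\mapsto Ny+v$ to the list and repeat. Otherwise stop. Each added map removes at least $\kappa^32^d/16$ points from $\Omega$, so there are at most $16/\kappa^3$ additions. ∎

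**Lemma 18.** *Given a $(d,\Lambda)$-filter $E$ and $\rho\le1/2$, one can efficiently list $\rho^{-O(1)}$ affine subspaces of dimension $d$ with the following property. Suppose that*

1. *$Y\subseteq A\setminus E$ for some $d$-dimensional affine subspace $A$;*
2. *$|Y|\ge\rho2^d$, and $D(x)\ge\rho2^{-d}$ for all $x\in Y$.*

*Then some listed $V$ has $|V\cap Y|\ge\rho^{O(1)}2^d$.*

*Proof.* Apply Corollary 13 with $\xi=\rho^2/2$. It returns at most $5/\rho^2$ graphs. Put $\sigma=\rho^3/10$, and apply Claim 17 with $\zeta=\sigma^2/2$ to the function defining each graph. Output the graphs of all the resulting affine maps, in the original coordinates.

Fix $Y$ and $A$. At most $\rho2^d/2$ points of $Y$ lie outside the graphs from Corollary 13. One of these graphs, $G$, therefore has $|G\cap Y|\ge\sigma2^d$.

Work in the coordinates $(y,z)$ of $G$. Projection onto $y$ is injective on $G$, so the projection of $A$ has at least $\sigma2^d$ points. Its fibers in $A$ thus have size at most $1/\sigma$. Choose an affine section of this projection, translate it by the directions of a fiber, and extend each translate affinely to $\mathbb F_2^d$. This covers $A$ by the graphs of at most $1/\sigma$ affine maps.

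One of those graphs contains at least $\sigma^22^d$ points of $G\cap Y$. By Claim 17, at least half that many lie on listed subspaces. The list has size $\rho^{-O(1)}$, so one of its members contains $\rho^{O(1)}2^d$ points of $Y$. ∎

**Proof of Theorem 3.** In the first case, use LPN mode and the filters of Lemma 14 with $\eta=1/4$. In the second, use unconditional mode and $E_d=\emptyset$. Apply Lemma 18 for every $d$, with $\rho=w$, and take the union of the lists.

If $A$ is a $d$-dimensional $w$-component, then $Y=A\setminus E_d$ satisfies the assumptions of the lemma. Some listed $V$ of dimension $d$ therefore has $|V\cap A|\ge w^{O(1)}2^d$. The finder's accuracy is $w^{O(1)}/n$, and the running times follow as in Section 4. ∎

**Remark 19.** Let $w=2^{-t}$. The uniform distribution on $\mathbb F_2^n$ is the equal mixture of the cosets of a subspace $W$ of codimension $t$, for every choice of $W$. Take $W$ at random. For a fixed linear $V$ of codimension $t$, we have $V^\perp\cap W^\perp=\{0\}$ except with probability at most $2^{2t-n}$. In that case, every coset of $V$ meets every coset of $W$ in dimension exactly $n-2t$. Thus a list of size $o(2^{n-2t})$ must lose $t=\log_2(1/w)$ dimensions.

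**Proof of Theorem 4.** Let $D=U_B$. By Fact 8, $S$ is covered by $K'=K^{O(1)}$ cosets of a subspace of some dimension $d$, with $|S|/K'\le2^d\le|S|$. The assumption on $B$ gives $|S|/K\le|B|\le K|S|$. In particular, the empty set is a $(d,K)$-filter for $D$.

Put $\rho=1/(KK')$. One of the cosets, $A$, has $|A\cap S\cap B|\ge\rho2^d$, and every point of $B$ has mass at least $\rho2^{-d}$. Run Lemma 18 in LPN mode for every dimension. Applied to $Y=A\cap S\cap B$, it guarantees a listed affine subspace $V$ with
$$|V|=2^d\le|S|,\qquad|V\cap S|\ge\kappa|S|,$$
where $\kappa=K^{-O(1)}$ is known.

Let $V_0$ be the linear subspace parallel to $V$. Choose one point $s_j\in S$ in each coset of $V_0$ that meets $S$. The sets $s_j+(V\cap S)$ are disjoint subsets of $S+S$, so there are at most $K/\kappa$ such cosets. It therefore suffices to output the linear subspaces parallel to the listed ones.

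If $B=S$, estimate the mass of each listed affine subspace to within $\kappa/4$. Among those with estimate at least $3\kappa/4$, choose one of smallest dimension, as in [Pen26]. Its dimension is at most $d$ and its mass is at least $\kappa/2$. The same argument covers $S$ by at most $2K/\kappa$ of its translates. ∎

## 6 Reducing Noisy Parities to Density Estimation

We finish with the converse of Theorem 1. The encoding is from [CDV21]. We check that it works even when the learner does not return subspaces.

**Proposition 20.** *Let $\theta\le1/2$. Suppose that mixtures of two subspaces of $\mathbb F_2^{n+1}$, with weights at least $\theta$, can be learned to total variation error $\theta/16$ by an explicit hypothesis. Then LPN with bias $\theta$ can be solved with one run of the learner and $O(n\log n)$ evaluations of its hypothesis.*

*Proof.* The LPN distribution is $D=\theta U_A+(1-\theta)U_{\mathbb F_2^{n+1}}$, where $A=\{(a,\langle s,a\rangle):a\in\mathbb F_2^n\}$. Learn $h$, and let $g(a)$ be a bit $b$ maximizing $h(a,b)$.

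For each $a$, the correct label has $D$-mass exactly $\theta2^{-n}$ greater than the incorrect one. Each $a$ with $g(a)\ne\langle s,a\rangle$ therefore contributes at least $\theta2^{-n}$ to $\|D-h\|_1$. Since $\|D-h\|_1\le\theta/8$, the function $g$ errs on at most an eighth of its inputs.

For uniform $a$, it follows that $g(a+e_i)+g(a)=s_i$ with probability at least $3/4$. A majority vote over $O(\log n)$ trials for each $i$ recovers $s$. ∎

## Appendix A. The Parity Finder

**Proof of Lemma 10.** Let $\alpha=\max_s|\mathbb E[\beta\chi_s(y)]|$, attained at $s^*$. We run the procedure on both $\beta$ and $-\beta$, so we may assume $\mathbb E[\beta\chi_{s^*}(y)]=\alpha$.

In each mode we generate a list of candidates, include the constant function $1$, and close the list under negation. We estimate every correlation to within $\gamma/4$ and return the best candidate. It suffices that some candidate has correlation at least $\alpha-\gamma/2$. This is automatic if $\alpha<\gamma/2$, so assume $\alpha\ge\theta:=\gamma/2$.

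*Unconditional mode.* Pad $y$ with zeros to length $n$, and draw $b\in\{\pm1\}$ with conditional mean $\beta$. Apply Fact 7 a total of $O(\log(1/\delta))$ times. A successful run gives correlation at least $\alpha-2\cdot2^{-n^{0.99}}$, which suffices for large $n$.

*LPN mode.* We use the random-subspace argument of [FGKP09]. We may assume that the solver works for every secret in dimension $d$. To arrange this, pad the examples with uniform coordinates and add a known random parity to the labels. Write $T=T(n,\theta)$.

Define a distribution $\mu$ on $\mathbb F_2^{d+1}$ as follows. Draw $(y,\beta)$. With probability $|\beta|$, output $(y,b)$, where $(-1)^b=\mathrm{sign}(\beta)$. Otherwise output a uniform point. Let $\hat\mu(\omega)=\mathbb E_\mu\chi_\omega$ and $\omega^*=(s^*,1)$. Then $\hat\mu(\omega^*)=\alpha$. The uniform part contributes only at $\omega=0$, so Parseval's identity gives
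$$\sum_{\omega\ne0}\hat\mu(\omega)^2\le2^{d+1}\sum_a\nu(a)^2\le2\Lambda.$$

Set $r=\lceil10T\rceil$ and $m=\lceil\log_2(4\Lambda r^2)\rceil$. In one trial, choose independent uniform vectors $v_1,\dots,v_m\in\mathbb F_2^{d+1}$ and a uniform $t\in\{1/r,2/r,\dots,1\}$. Generate each example for the solver in two steps:

1. Add a fresh uniform element of $\mathrm{span}(v_1,\dots,v_m)$ to a sample from $\mu$.
2. With probability $1-t$, replace the result by a uniform point.

The resulting distribution $\mu'$ satisfies
$$\hat\mu'(\omega)=t\,\hat\mu(\omega)\,\mathbf 1[\omega\perp v_1,\dots,v_m]\qquad(\omega\ne0).$$
For comparison, the LPN distribution with secret $s^*$ and bias $\theta$ has coefficient $\theta$ at $\omega^*$, and coefficient $0$ at every other nonzero $\omega$.

The vector $\omega^*$ is orthogonal to all the $v_i$ with probability $2^{-m}$. Conditioned on this, each $\omega\notin\{0,\omega^*\}$ is orthogonal to all of them with probability $2^{-m}$. By Markov's inequality, with conditional probability at least $1/2$,
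$$\sum_{\omega\notin\{0,\omega^*\}}\hat\mu'(\omega)^2\le4\Lambda2^{-m}\le r^{-2}.$$
Independently, $|t\alpha-\theta|\le1/r$ with probability at least $1/r$.

When these events hold, Parseval's identity and Cauchy–Schwarz show that $\mu'$ is within total variation distance $1/r$ of the LPN distribution. The solver reads at most $T$ examples, so it returns $s^*$ with probability at least $2/3-1/10$.

One trial thus succeeds with probability $\Omega(1/(\Lambda T^3))$. After $O(\Lambda T^3\log(1/\delta))$ trials, the parity $\chi_{s^*}$ is among the candidates with probability at least $1-\delta$. ∎
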